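\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\setlist[enumerate]{label=\((\roman*)\)}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\csn}{csn}
\DeclareMathOperator{\re}{Re}
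\DeclareMathOperator{\im}{Im}

\title[Strong factorization for arbitrary Lie groups]{Strong factorization of smooth, analytic, and ultradifferentiable vectors for arbitrary Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a bounded strong factorization theorem of Dixmier--Malliavin type for the smooth, analytic, and ultradifferentiable vectors of representations of an arbitrary connected Lie group. It settles the conjecture of Gimperlein, Kr\"otz, and Lienau on analytic vectors, as well as its smooth counterpart due to Chaves et al. The representation may grow like $e^{A|x|\log|x|}$, and we show that this rate is optimal. For Banach representations and non-quasianalytic classes, the factor can be supported in any neighborhood of the identity.
\end{abstract}

\maketitle

\section{Introduction}

A left module $\mathcal M$ over an algebra $\mathcal A$ without unit has the \emph{weak factorization property} if it is spanned by the products $a\cdot m$, and the \emph{strong factorization property} if each of its elements is a single such product. When $\mathcal M$ carries a bornology, one speaks of the \emph{bounded strong factorization property} if every bounded set equals $a\cdot B'$ for some $a\in\mathcal A$ and some bounded set $B'\subseteq\mathcal M$.

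The modules studied here come from a representation $\pi$ of a Lie group $G$ on a locally convex space $E$. Sufficiently decreasing functions on $G$ act by
\begin{equation}\label{eq:action}
\Pi(f)v=\int_G f(x)\,\pi(x)v\,dx .
\end{equation}
Dixmier and Malliavin \cite{DM} proved that the smooth vectors $E^\infty$ of a continuous Fr\'echet representation factorize weakly over the test function algebra $\cD(G)$. They obtained strong factorization when the Lie algebra has a basis of toroidal elements, and, with a Schwartz factor, for unitary representations of simply connected nilpotent groups. Gimperlein, Kr\"otz, and Lienau \cite{GKL} proved weak factorization for the analytic vectors $E^\omega$ of $F$-representations over the algebra $\mathcal A(G)$ of superexponentially decreasing analytic functions, and they conjectured that one product suffices.

Their conjecture has since been strengthened and given a smooth companion. A representation on a Fr\'echet space is of \emph{exponential type} if every continuous seminorm grows at most exponentially along every orbit. This includes all $F$-representations. Write $\cK(G)$ for the algebra of smooth functions whose invariant derivatives all decrease superexponentially.

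\begin{conjecture}[{\cite[Conjecture 6.4]{GKL}, \cite[Conjectures 1.3 and 1.4]{CDHVZ}}]\label{conj}
For a representation of exponential type of a connected Lie group $G$ on a Fr\'echet space $E$,
\begin{enumerate}
\item $E^\omega$ has the bounded strong factorization property over $\mathcal A(G)$;
\item $E^\infty$ has the bounded strong factorization property over $\cK(G)$.
\end{enumerate}
\end{conjecture}

Part $(i)$ was proved for $\R^n$ by Debrouwere, Prangoski, and Vindas \cite{DPV}, and for compact groups by Debrouwere, Huttener, and Vindas \cite{DHV}. Both papers also treat ultradifferentiable vectors. Earlier, strong factorization for Banach representations of $\R^n$ and $SL_2(\R)$ had been noted in \cite{GKL}. Part $(ii)$ is known in the toroidal case \cite[Section 4]{DM}, and Chaves, Debrouwere, Hern\'andez Alvarado, Vindas, and Zamora \cite{CDHVZ} recently proved it for exponential solvable groups. We remove all restrictions on the group.

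\begin{theorem}\label{thm:conj}
Both parts of Conjecture \ref{conj} hold for every connected Lie group.
\end{theorem}

For Banach representations, and in particular for unitary ones, we show that the sum in the Dixmier--Malliavin theorem can always be reduced to one term.

\begin{theorem}\label{thm:banach}
Let $\pi$ be a continuous representation of a Lie group $G$ on a Banach space $E$, and let $V$ be a neighborhood of the identity. Every bounded subset of $E^\infty$ equals $\Pi(f)B'$ for some $f\in\cD(G)$ with $\supp f\subseteq V$ and some bounded set $B'\subseteq E^\infty$.
\end{theorem}

These are special cases of Theorems \ref{thm:main} and \ref{thm:support}, which extend the factorization theorems of \cite{DHV} from compact groups to all Lie groups, for the same ultradifferentiable classes and for all sequentially complete spaces. Moreover, exponential type is more than is needed. It suffices that each continuous seminorm $p$ admits a continuous seminorm $q$ with
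\begin{equation}\label{eq:factorial}
p(\pi(x)v)\le e^{A|x|\log(1+|x|)}q(v),\qquad x\in G,\ v\in E,
\end{equation}
where $|x|$ is the distance to the identity and the constant $A$ is fixed. This is the exact threshold: by Theorem \ref{thm:sharp}, strong factorization fails, already for $G=\R$, once $A$ is allowed to depend on $p$.

Our factor is the convolution kernel of $e^{-a\psi(\sqrt\Delta)}$, where $\Delta$ is an invariant Laplacian and $\psi$ is an entire regularization of the weight function. The use of entire functions of $\sqrt\Delta$, controlled by finite propagation speed as in \cite{CGT}, comes from \cite{GKL}. Zero-free entire multipliers appear in \cite[Section 6]{GKL} and are the basis of \cite{DPV,CDHVZ}. The main task is to apply the inverse multiplier $e^{a\psi(\sqrt\Delta)}$, which is not a differential operator, to a vector of a representation with no spectral theory. We cut this multiplier into pieces with Gaussian windows, in the spirit of the short-time Fourier transform used in \cite{DPV}, and extract powers of $\Delta$ from each piece by the binomial theorem. Choosing $\psi$ of small exponential type is what yields the rate in \eqref{eq:factorial}.

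The article is organized as follows. Section \ref{sec:spaces} introduces the function algebras and the spaces of vectors, and Section \ref{sec:statement} states the main theorem. Section \ref{sec:laplacian} estimates the kernels of functions of the Laplacian, and Section \ref{sec:multipliers} lets these act on a representation. The main theorem is proved in Section \ref{sec:proof}. Compactly supported factors are constructed in Section \ref{sec:support}, and Section \ref{sec:sharp} deals with optimality.

\section{Spaces of ultradifferentiable functions and vectors}\label{sec:spaces}

The letter $C$ denotes positive constants that may change from line to line.

\subsection{Weight functions}
As in \cite{BMT,DHV}, a \emph{weight function} is a continuous nondecreasing function $\sigma\colon[0,\infty)\to[0,\infty)$ that vanishes on $[0,1]$ and satisfies, as $t\to\infty$,
\[
(\alpha)\ \sigma(2t)=O(\sigma(t)),\qquad(\beta)\ \sigma(t)=O(t),\qquad(\gamma)\ \log t=o(\sigma(t)),
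\]
together with $(\delta)$: $\varphi(u)=\sigma(e^u)$ is convex. It is \emph{non-quasianalytic} if $\int_1^\infty\sigma(t)t^{-2}dt<\infty$. We extend $\sigma$ to an even function on $\R$ and set
\[
W_h(s)=W_h^\sigma(s)=\sup_{t\ge1}t^se^{-\sigma(t)/h},\qquad h>0,\ s\ge0 .
\]
This equals $\exp(\varphi^*(hs)/h)$, with $\varphi^*$ the Young conjugate, and it is nondecreasing in $h$ and $s$. The weight $\sigma_1(t)=\max\{0,t-1\}$ corresponds to analyticity.

\begin{lemma}\label{lem:weights}
Let $j,k\in\N$ and $h>0$.
\begin{enumerate}
\item $\sigma$ is Lipschitz, say with constant $c_\sigma$, and $k^k\le W_h(k)$ if $h\ge ec_\sigma$. If $\sigma(t)=o(t)$, then $k^k=O(W_h(k))$ for every $h$.
\item $W_h(j)W_h(k)\le W_h(j+k)\le W_{2h}(j)W_{2h}(k)$.
\item For each $r\ge1$ there is $K$, independent of $h$ and $k$, such that $r^kW_h(k)\le e^{1/h}W_{Kh}(k)$.
\item $\inf_{k\in\N}W_h(k)t^{-k}\le te^{-\sigma(t)/h}$ for $t\ge1$.
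\item For each $a>0$ and each integer $d\ge1$ there are $C,h'>0$ such that
\[
(k+1+|z|)^{k+d}\le CW_{h'}(k)\,e^{a\sigma(\re z)+ac_\sigma|\im z|},\qquad k\in\N,\ z\in\C.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
$(i)$ By convexity, the right derivatives satisfy $t\sigma'(t)=\varphi'(\log t)\le\sigma(et)\le Ct$ for $t\ge1$. The other claims follow from $\sup_{t\ge0}t^ke^{-t/s}=(sk/e)^k$.

$(ii)$ The function $\log W_h$ is convex and vanishes at $0$, hence is superadditive. The second inequality is immediate from the definition.

$(iii)$ Use $\sigma(rt)\le K(\sigma(t)+1)$, which follows from $(\alpha)$.

$(iv)$ For $s=\varphi'(\log t)/h$, the supremum defining $W_h(s)$ is attained at $t$. Take $k=\lfloor s\rfloor$.

$(v)$ The left side is at most $2^{k+d}\max\{k+d,|z|\}^{k+d}$. We have $|z|^{k+d}\le W_{1/a}(k+d)e^{a\sigma(|z|)}$ and $\sigma(|z|)\le\sigma(\re z)+c_\sigma|\im z|$. Now apply $(i)$--$(iii)$.
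\end{proof}

The symbol $\star$ stands for one of the classes $\{\sigma\}$ (Roumieu), $(\sigma)$ (Beurling), or $\infty$ (smooth). In the Beurling case we assume $\sigma(t)=o(t)$, as is done in \cite{DHV}. A positive sequence $M=(M_k)_{k\in\N}$ is \emph{$\{\sigma\}$-admissible} if $M_k=O(W_h(k))$ for some $h$, and \emph{$(\sigma)$-admissible} if this holds for all $h$. Every positive sequence is \emph{$\infty$-admissible}.

The next lemma reduces everything to the Roumieu case. This reduction is the one used in \cite{DHV}, and the construction is modeled on \cite[Lemma 1.6]{BMT}.

\begin{lemma}\label{lem:reduction}
Let $\star$ be $(\sigma)$ or $\infty$, and let $M$ be $\star$-admissible. There is a weight function $\tau$ such that $M$ is $\{\tau\}$-admissible and every $\{\tau\}$-admissible sequence is $\star$-admissible. If $\star=\infty$ or $\sigma$ is non-quasianalytic, then $\tau$ can be taken non-quasianalytic.
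\end{lemma}
\begin{proof}
If $\star=\infty$, put $\sigma(t)=\max\{0,\log t\}$. In both cases there are positive integers $j_k\to\infty$ and numbers $t_k\ge1$ with
\[
M_k\le C2^kt_k^ke^{-j_k\sigma(t_k)},\qquad k\in\N .
\]
In the smooth case, take $j_k=\max\{1,\lfloor k/2\rfloor\}$ and $t_k$ large. In the Beurling case, write $M_k\le C_jW_{1/j}(k)$, let $j_k$ be the largest $j\le k+1$ with $C_j\le C_12^k$, and let $t_k$ attain the supremum defining $W_{1/j_k}(k)$.

Choose $0=s_0<s_1<\cdots$ with $s_{j+1}\ge2s_j$, increasing so fast that for $j\ge1$:
\begin{itemize}
\item $s_j\ge\sigma(t_k)$ whenever $j_k=j$;
\item $\sigma(t)\le t/(j+1)^2$ whenever $\sigma(t)\ge s_j$;
\item in the non-quasianalytic case, $\int_{\{t>0:\,\sigma(t)>s_j\}}\sigma(t)t^{-2}dt\le2^{-j}$.
\end{itemize}
The convex function $\Phi(s)=\sum_{j\ge0}\max\{0,s-s_j\}$ satisfies
\[
\max\{1,j/2\}\,s\le\Phi(s)\le(j+1)s,\qquad s_j\le s\le s_{j+1},
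\]
and therefore $\Phi(2s)\le12\Phi(s)$. Hence $\tau=\Phi\circ\sigma$ is a weight function with $\sigma=o(\tau)$, and it is non-quasianalytic when required. Since $\tau(t_k)\le j_k\sigma(t_k)$, we have $M_k\le C2^kW_1^\tau(k)$, so $M$ is $\{\tau\}$-admissible. In the Beurling case, $\sigma=o(\tau)$ gives $W^\tau_h=O(W_{h'}^\sigma)$ for all $h,h'>0$.
\end{proof}

\subsection{Convolution algebras}
Let $G$ be a connected Lie group of dimension $n\ge1$, with left Haar measure $dx$ and modular function $\delta_G$. (For a disconnected group, one applies our results to the identity component and extends the factor by zero.) Fix a basis $X_1,\dots,X_n$ of the Lie algebra. Let $|x|$ be the distance from $x$ to the identity $e$ in the right-invariant Riemannian metric for which this basis is orthonormal. Then $|xy|\le|x|+|y|$ and $|x^{-1}|=|x|$. Since volume grows at most exponentially, we may fix $c_0>0$ with $\int_Ge^{-c_0|x|}dx<\infty$ and $\delta_G(x)\le e^{c_0|x|}$.

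Let $L(x)u(y)=u(x^{-1}y)$ and $R(x)u(y)=u(yx)$, and put $L_i=dL(X_i)$ and $R_i=dR(X_i)$. For a word $I=(i_1,\dots,i_k)$ we write $|I|=k$ and $L^I=L_{i_1}\cdots L_{i_k}$, and similarly $R^I$ and $X^I$.

Put $\ell(r)=r\log(1+r)$ and, for $A,N\ge0$,
\[
\omega_{A,N}(x)=e^{A\ell(|x|)+N|x|},\qquad\|f\|_{A,N}=\sup_{x\in G}\omega_{A,N}(x)|f(x)| .
\]
The inequality $\log(1+t)\le t$ gives $\ell(r+s)\le\ell(r)+\ell(s)+r+s$, whence
\begin{equation}\label{eq:submult}
\omega_{A,N}(xy)\le\omega_{A,N+A}(x)\,\omega_{A,N+A}(y).
\end{equation}
The continuous functions with $\|f\|_{A,N}<\infty$ for all $N$ therefore form a Fr\'echet algebra $\cR_A(G)$ under convolution. The group acts continuously on it by $L$ and $R$, and
\begin{equation}\label{eq:translate}
\|L(x)f\|_{A,N}\le\omega_{A,N+A}(x)\|f\|_{A,N+A}.
\end{equation}

We let $\cK_A^\star(G)$ consist of the smooth $f$ for which $\{L^IR^Jf/M_{|I|+|J|}\}_{I,J}$ is bounded in $\cR_A(G)$ for some $\star$-admissible $M$. A subset is bounded if this holds uniformly over its elements. The identity $L^IR^J(f*g)=L^If*R^Jg$ and Lemma \ref{lem:weights}$(ii)$ show that $\cK_A^\star(G)$ is an algebra. For $A=0$ we recover $\cK_0^\infty(G)=\cK(G)$ and $\cK_0^{\{\sigma_1\}}(G)=\mathcal A(G)$; the latter is defined in \cite{GKL} as the space of analytic vectors of $L\otimes R$ on $\cR_0(G)$. Finally, $\cD^\star(G)$ consists of the $f\in\cD(G)$ with $\sup|L^If|\le M_{|I|}$ for some $\star$-admissible $M$.

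\subsection{Ultradifferentiable vectors}
Let $E$ be a sequentially complete locally convex Hausdorff space, and let $\csn(E)$ be its set of continuous seminorms. A \emph{representation} is a homomorphism $\pi$ from $G$ into the group of topological automorphisms of $E$. The orbit of $v$ is $\gamma_v(x)=\pi(x)v$, and $v$ is \emph{smooth} if $\gamma_v$ is. In that case we write $X^Iv$ for the derived action, so that $\gamma_{X^Iv}=R^I\gamma_v$.

Call $B\subseteq E$ \emph{$\pi$-bounded} if $\pi(K)B$ is bounded for each compact $K\subseteq G$. For locally equicontinuous $\pi$ this just means that $B$ is bounded. A set $B$ of smooth vectors is \emph{$M$-bounded} if
\[
\{X^Iv/M_{|I|}: v\in B,\ I\text{ a word}\}
\]
is $\pi$-bounded. The \emph{bounded subsets of $E^\star$} are the sets that are $M$-bounded for some $\star$-admissible $M$, and $E^\star$ is their union.

\begin{remark}\label{rem:frames}
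These definitions agree with those given in charts. Let $(Y_i)$ and $(Z_i)$ be real analytic frames near a compact set $K$. For $|I|=k$, Leibniz' rule gives $Y^I=\sum_{|J|\le k}a_{IJ}Z^J$ with
\[
\sum_{|J|=j}\sup_K|a_{IJ}|\le C^kk^{k-j}\le(eC)^k(k-j)!.
\]
To see this, apply Cauchy's inequalities on complex neighborhoods that shrink by a fixed multiple of $1/k$ at each step. Each of the $k-j$ derivatives that fall on a coefficient then costs a factor $O(k)$. By Lemma \ref{lem:weights}, $(eC)^k\sum_{j\le k}(k-j)!M_j$ is $\star$-admissible whenever $M$ is. So we may pass freely between invariant frames and coordinate frames on compact sets.

It follows, using Taylor's formula, that $B$ is bounded in $E^\star$ exactly when its orbits, near $e$, form a bounded set of functions of class $\star$ with values in the Banach space spanned by some closed absolutely convex bounded subset of $E$. For compact $G$ this is the definition in \cite{DHV}. For a continuous Fr\'echet representation, $E^\infty$ is the usual space with its usual bounded sets, and $E^{\{\sigma_1\}}=E^\omega$, with the bornology used in \cite{DPV,DHV}.
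\end{remark}

\section{The factorization theorem}\label{sec:statement}

Let $A\ge0$. We say that $\pi$ is of \emph{type $A$} if for every $\pi$-bounded set $B$ and every $p\in\csn(E)$ there are $C,N$ such that
\[
p(\pi(x)v)\le C\omega_{A,N}(x),\qquad x\in G,\ v\in B .
\]
Condition \eqref{eq:factorial} implies type $A$. Every representation of a compact group is of type $0$, and so are the Fr\'echet representations of exponential type \cite[Lemma 2.2]{CDHVZ}. By \eqref{eq:translate}, $L$ is of type $A$ on $\cR_A(G)$.

If $\pi$ is of type $A$, the integral \eqref{eq:action} converges absolutely whenever $f\in\cR_A(G)$ and $\gamma_v$ is continuous.

\begin{lemma}\label{lem:action}
Let $\pi$ be of type $A$, and let $B$ be a $\pi$-bounded set of vectors with continuous orbits. Let $v\in B$ and $f,g\in\cR_A(G)$.
\begin{enumerate}
\item For each $p\in\csn(E)$ there are $C,N$, depending only on $p$ and $B$, such that $p(\pi(x)\Pi(f)v)\le C\omega_{A,N}(x)\|f\|_{A,N}$ for all $x\in G$.
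\item $\Pi(f)v$ has a continuous orbit, and $\Pi(g)\Pi(f)v=\Pi(g*f)v$.
\item If $f$ is smooth and all $L^If$ lie in $\cR_A(G)$, then $\Pi(f)v$ is smooth and $X^I\Pi(f)v=\Pi(L^If)v$. In particular, $\Pi(f)B$ is bounded in $E^\star$ if $f\in\cK_A^\star(G)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\pi(x)\Pi(f)v=\int_Gf(y)\pi(xy)v\,dy=\Pi(L(x)f)v$. So $(i)$ follows from \eqref{eq:submult}, and $(ii)$ from $(i)$ and Fubini's theorem. In $(iii)$, Taylor's formula and \eqref{eq:translate} show that $x\mapsto L(x)f$ is smooth with values in $\cR_A(G)$. Compose this map with the continuous linear map $f\mapsto\Pi(f)v$.
\end{proof}

Thus $E^\star$ is a left module over $\cK^\star_A(G)$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $G$ be a connected Lie group, let $A\ge0$, and let $\pi$ be a representation of type $A$ on a sequentially complete locally convex Hausdorff space $E$. For each class $\star\in\{\{\sigma\},(\sigma),\infty\}$, the module $E^\star$ has the bounded strong factorization property over $\cK^\star_A(G)$. In particular,
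\[
E^\star=\Pi(\cK^\star_A(G))E^\star .
\]
\end{theorem}

Theorem \ref{thm:conj} is the case $A=0$ with $\star=\{\sigma_1\}$ or $\star=\infty$. A representation of type $0$ is of every type $A$, so in Theorem \ref{thm:conj} the factor can even be chosen to decrease like $e^{-A|x|\log|x|}$ for any prescribed $A$. The proof also applies to the algebras themselves.

\begin{corollary}\label{cor:algebra}
The algebra $\cK_A^\star(G)$ has the bounded strong factorization property over itself. In particular, every element of $\mathcal A(G)$, respectively $\cK(G)$, is the convolution of two elements of the same algebra.
\end{corollary}

Both statements are proved in Section \ref{sec:proof}.

\section{Functions of the Laplacian}\label{sec:laplacian}

Let $\Delta=-\sum_iX_i^2$, an element of the enveloping algebra. The representation $L$ is unitary on $L^2(G)$. By Nelson's theorems \cite{Nelson}, the closure $D$ of $-\sum_iL_i^2$ on $\cD(G)$ is self-adjoint and nonnegative, and $\cH^\infty=\bigcap_j\operatorname{dom}D^j$ is the space of smooth functions $u$ with $L^Iu\in L^2(G)$ for all $I$. Put $\Lambda=\sqrt D$.

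We use finite propagation speed \cite{CGT}: for $u\in\cD(G)$, the function $u_t=\cos(t\Lambda)u$ is supported within distance $|t|$ of $\supp u$. The usual proof applies to $D$. Namely, let $\phi$ be the distance to $\supp u$, truncated at an arbitrary height. For $s>0$, integration by parts shows that $\mathcal E(t)=\int_Ge^{s\phi}(|\partial_tu_t|^2+\sum_i|L_iu_t|^2)\,dx$ satisfies $|\mathcal E'|\le s\mathcal E$, and one lets $s\to\infty$.

The first lemma is a quantitative form of the commutator argument of Nelson and Goodman \cite{Nelson,Goodman}.

\begin{lemma}\label{lem:bernstein}
There is $C$ such that, for all $u\in\cH^\infty$, $x\in G$, $k\in\N$, and $|I|=k$,
\[
|L^Iu(x)|\le C^{k+1}e^{c_0|x|}\,\|(k+1+\Lambda)^{k+n+1}u\|_2 .
\]
\end{lemma}
\begin{proof}
Write $N_k(u)=\max_{|I|=k}\|L^Iu\|_2$. Let $\nu_k$ be the supremum of $N_k(u)$ over the unit vectors in the range of $1_{[0,r]}(\Lambda)$. Each $[D,L_i]$ is a linear combination of words of length two. Hence, for $|I|=k$, the commutator $[D,L^I]$ is a combination of words of length $k+1$ whose coefficients have absolute sum at most $Ck$. For a unit vector $u$ as above,
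\[
\sum_i\|L_iL^Iu\|_2^2=(L^IDu,L^Iu)+([D,L^I]u,L^Iu)\le r^2\nu_k^2+Ck\nu_kN_{k+1}(u).
\]
Taking the maximum over $I$ gives $\nu_{k+1}\le(r+Ck)\nu_k$, so $\nu_k\le(r+Ck)^k$.

For general $u\in\cH^\infty$, apply this to $u_r=1_{[r-1,r)}(\Lambda)u$, $r=1,2,\dots$. The Cauchy--Schwarz inequality yields
\[
N_k(u)\le C^k\sum_{r\ge1}\frac1r\|(k+1+\Lambda)^{k+1}u_r\|_2\le2C^k\|(k+1+\Lambda)^{k+1}u\|_2 .
\]
Finally, apply the local Sobolev inequality $|w(e)|\le C\max_{j\le n}N_j(w)$ to $w=R(x)L^Iu$. Here $R(x)$ commutes with each $L_i$ and has norm $\delta_G(x)^{-1/2}$ on $L^2(G)$.
\end{proof}

Let $F$ be a Borel function on $[0,\infty)$ with $\lambda^jF(\lambda)$ bounded for all $j\in\N$. By Lemma \ref{lem:bernstein}, there is a unique $\kappa_F\in L^2(G)$ such that
\[
(F(\Lambda)u)(e)=\int_G\kappa_F(x)u(x)\,dx,\qquad u\in L^2(G),
\]
and $\|\kappa_F\|_2\le C\sup_{\lambda\ge0}(1+\lambda)^{n+1}|F(\lambda)|$. Since $D$ is real and self-adjoint, functions of $\Lambda$ are symmetric for the bilinear form $\int_Guw\,dx$. This gives $\Phi(\Lambda)\kappa_F=\kappa_{\Phi F}$ for bounded $\Phi$, and then, by truncation, for polynomially bounded $\Phi$. Therefore $\kappa_F\in\cH^\infty$, and Lemma \ref{lem:bernstein} gives
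\begin{equation}\label{eq:global}
|L^I\kappa_F(x)|\le C^{k+1}e^{c_0|x|}\sup_{\lambda\ge0}\,(k+1+\lambda)^{k+2n+2}|F(\lambda)|,\qquad|I|=k .
\end{equation}

As $F(\Lambda)$ commutes with right translations, $F(\Lambda)u(x)=\int_G\kappa_F(y)u(yx)\,dy$. Taking transposes, we find $F(\Lambda)u=\kappa_F*u$ for $u\in\cD(G)$. This extends to $u\in L^2(G)$ if $\kappa_F$ is integrable. We obtain
\begin{equation}\label{eq:rules}
\kappa_F(x)=\delta_G(x)^{-1}\kappa_F(x^{-1}),\qquad\kappa_{\lambda^2F}=D\kappa_F,\qquad\kappa_{FH}=\kappa_F*\kappa_H,
\end{equation}
where the first identity comes from comparing the two formulas for $F(\Lambda)u$ at $e$, and the last one requires $\kappa_F\in L^1(G)$. If $F(\lambda)=\int_\R g(t)\cos(t\lambda)\,dt$ with $g\in\cD(\R)$ even, finite propagation speed shows that
\begin{equation}\label{eq:support}
\supp g\subseteq[-r,r]\quad\Longrightarrow\quad\supp\kappa_F\subseteq\{x:|x|\le r\}.
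\end{equation}

From now on $d=2n+4$ and $S_b=\{z\in\C:|\im z|\le b\}$. The point of the next estimate is its uniformity in both $b$ and $k$.

\begin{proposition}\label{prop:kernel}
There is $c\ge1$ with the following property. Let $b\ge1$, and let $F$ be even and holomorphic near $S_b$, with $z^jF(z)$ bounded on $S_b$ for all $j\in\N$. Then, for all $x\in G$, $k\in\N$, and $|I|=k$,
\[
|L^I\kappa_F(x)|\le c^{k+1}e^{2b+(c_0-b)|x|}\sup_{z\in S_b}(k+1+|z|)^{k+d}|F(z)| .
\]
\end{proposition}
\begin{proof}
Denote the supremum by $\Gamma$, and put $r=|x|$ and $k'=k+2n+2$. For $r\le2$ the claim follows from \eqref{eq:global}, so let $r>2$. Write $F(\lambda)=\int_\R g(t)\cos(t\lambda)\,dt$, where $g(t)=\frac1{2\pi}\int_\R F(\lambda)e^{it\lambda}d\lambda$. Shifting the contour to $\im z=\pm b$ gives
\[
|g^{(j)}(t)|\le\Gamma(k+1)^{j-k'}e^{-b|t|},\qquad0\le j\le k' .
\]

We use an Ehrenpreis cut-off. Let $1-\chi$ be the convolution of the indicator function of $[-r+\frac32,r-\frac32]$ with $k'$ copies of a fixed even nonnegative bump function, rescaled to have integral one and support in $[-\frac1{2k'},\frac1{2k'}]$. Then $\chi(t)=0$ for $|t|\le r-2$, $\chi(t)=1$ for $|t|\ge r-1$, and $|\chi^{(j)}|\le(C(k+1))^j$ for $j\le k'$.

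Put $F_1(\lambda)=\int_\R\chi(t)g(t)\cos(t\lambda)\,dt$. By \eqref{eq:support} applied to $F-F_1$, the kernels $\kappa_F$ and $\kappa_{F_1}$ agree near $x$. For $j\le k'$, Leibniz' rule gives
\[
|\lambda|^j|F_1(\lambda)|\le\|(\chi g)^{(j)}\|_{L^1}\le2C^j\Gamma(k+1)^{j-k'}e^{-b(r-2)} .
\]
Hence $(k+1+|\lambda|)^{k'}|F_1(\lambda)|\le2(1+C)^{k'}\Gamma e^{-b(r-2)}$, and it remains to apply \eqref{eq:global} to $F_1$.
\end{proof}

\section{Entire multipliers}\label{sec:multipliers}

Fix $A\ge0$, and put $\eps=1/(A+1)$ and $\Omega(z)=\exp(e^{\eps|\im z|})$. Let $\cU$ be the space of entire functions $F$ such that $(1+|z|)^j|F(z)|\Omega(z)^{-1/j}$ is bounded for every $j\ge1$. It is an algebra, it is stable under multiplication by polynomials, and it contains the Fourier transforms of test functions. For $F\in\cU$ set
\[
[F]_k=\sup_{z\in\C}(k+1+|z|)^{k+d}|F(z)|/\Omega(z),\qquad k\in\N,
\]
and let $\kappa_F$ denote the kernel of the even part of $F$.

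\begin{lemma}\label{lem:decay}
For each $N$ there is $C_N$ such that
\[
\|L^I\kappa_F\|_{A,N}\le C_Nc^{|I|}[F]_{|I|}
\]
for all $F\in\cU$ and all words $I$. Moreover, $\kappa_{FH}=\kappa_F*\kappa_H$ if $F,H\in\cU$ and $F$ is even.
\end{lemma}
\begin{proof}
Given $x$, apply Proposition \ref{prop:kernel} with $b=(A+1)\log(e+|x|)$. On $S_b$ we have $\Omega\le e^{e+|x|}$, so
\[
|L^I\kappa_F(x)|\le c^{|I|+1}[F]_{|I|}\,e^{e+(c_0+1)|x|}(e+|x|)^{(A+1)(2-|x|)} .
\]
The last two factors remain bounded after multiplication by $\omega_{A,N}(x)$. The product formula follows from \eqref{eq:rules}.
\end{proof}

\begin{lemma}\label{lem:calculus}
Let $\pi$ be of type $A$, and let $v$ be a smooth vector.
\begin{enumerate}
\item $\Pi(\kappa_{z^2F})v=\Pi(\kappa_F)\Delta v$ for all $F\in\cU$.
\item If $\Pi(\kappa_\Theta)v=0$ whenever $\Theta$ is the Fourier transform of an even test function, then $v=0$.
\end{enumerate}
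\end{lemma}
\begin{proof}
$(i)$ Put $\check\gamma_v(x)=\pi(x^{-1})v$. Then $L^I\check\gamma_v=\check\gamma_{X^Iv}$, and $\Pi(\kappa_F)v=\int_G\kappa_F\check\gamma_v\,dx$ by the first identity in \eqref{eq:rules}. Invariance of the Haar measure gives $\int_GL_i\phi\,dx=0$ whenever $\phi$ is smooth and $\phi,L_i\phi$ are integrable. By Lemma \ref{lem:decay} we may therefore integrate by parts, after pairing with an element of $E'$:
\[
\Pi(\kappa_{z^2F})v=\int_G(D\kappa_F)\,\check\gamma_v\,dx=\int_G\kappa_F\,\check\gamma_{\Delta v}\,dx=\Pi(\kappa_F)\Delta v .
\]

$(ii)$ Let $\Theta$ be the Fourier transform of an even test function supported in $[-1,1]$, with $\Theta(0)=1$. Given $v'\in E'$, choose $\phi\in\cD(G)$ equal to $\langle v',\gamma_v\rangle$ on $\{|x|\le1\}$. For $0<s\le1$, \eqref{eq:support} gives
\[
0=\langle v',\Pi(\kappa_{\Theta(s\,\cdot)})v\rangle=(\Theta(s\Lambda)\phi)(e).
\]
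By Lemma \ref{lem:bernstein} and the spectral theorem, the right side tends to $\phi(e)=\langle v',v\rangle$ as $s\to0$.
\end{proof}

We now construct the factors. Let $\rho$ be an even real Schwartz function of integral one whose Fourier transform is supported in $[-\eps/2,\eps/2]$. It extends to an entire function with $|\rho(z)|\le C(1+|z|)^{-3}e^{\eps|\im z|/2}$, and $\int_\R\rho(z-s)\,ds=1$ for all $z\in\C$. Since $\sigma$ is Lipschitz, the even entire function $\psi(z)=\int_\R\sigma(s)\rho(z-s)\,ds$ satisfies
\begin{equation}\label{eq:psi}
|\psi(z)-\sigma(\re z)|\le Ce^{\eps|\im z|/2},\qquad z\in\C .
\end{equation}
By $(\gamma)$, we have $e^{-a\psi}\in\cU$ for every $a>0$. Define
\[
f_a=\kappa_{e^{-a\psi}},\qquad\text{so that}\qquad f_a*f_{a'}=f_{a+a'} .
\]

\begin{lemma}\label{lem:factor}
For every $a>0$, the function $f_a$ belongs to $\cK_A^{\{\sigma\}}(G)$.
\end{lemma}
\begin{proof}
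By \eqref{eq:psi} and Lemma \ref{lem:weights}$(v)$, $[e^{-a\psi}]_k=O(W_{h'}(k))$ for some $h'$. Lemmas \ref{lem:decay} and \ref{lem:weights}$(iii)$ then give an $h$, independent of $N$, such that $\|L^If_a\|_{A,N}\le C_NW_h(|I|)$.

Write $u^\sharp(x)=\delta_G(x)^{-1}u(x^{-1})$. Then $\|u^\sharp\|_{A,N}\le\|u\|_{A,N+c_0}$ and $R_j(u^\sharp)=((L_j-\mu_j)u)^\sharp$, where $\mu_j=d\delta_G(X_j)$. As $f_a^\sharp=f_a$, we also get $\|R^Jf_a\|_{A,N}\le C_NW_h(|J|)$ after enlarging $h$. For the mixed derivatives, use $L^IR^Jf_a=L^If_{a/2}*R^Jf_{a/2}$ and Lemma \ref{lem:weights}$(ii)$.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

It remains to divide by $f_a$. We use the entire partition of unity
\[
\sum_{m\in\Z}\theta(z-m)=1,\qquad\theta(z)=\frac1{\sqrt\pi}\int_{-1/2}^{1/2}e^{-(z-s)^2}ds,
\]
which satisfies
\begin{equation}\label{eq:theta}
|\theta(z)|\le Ce^{(\im z)^2-(\re z)^2/2}.
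\end{equation}

\begin{proposition}\label{prop:division}
Let $\pi$ be of type $A$, and let $B$ be bounded in $E^{\{\sigma\}}$. There is $a>0$ such that, with $H_m(z)=\theta(z-m)e^{a\psi(z)}$, the series
\[
Tv=\sum_{m\in\Z}\Pi(\kappa_{H_m})v
\]
converges in $E$ for each $v\in B$. The set $T(B)$ is $\pi$-bounded, its elements have continuous orbits, and $v=\Pi(f_a)Tv$ for all $v\in B$.
\end{proposition}
\begin{proof}
Choose $h\ge ec_\sigma$ such that $B$ is $W_h$-bounded. Then choose $h_1$ with $(n+1)^kW_h(k)\le CW_{h_1}(k)$ for all $k$, and put $a=1/(2h_1)$.

\emph{Step 1: extracting powers of $z^2$.} We have $1+|z|\le(1+|m|)(1+|z-m|)$ and $\sigma(\re z)\le\sigma(m)+c_\sigma|z-m|$. Together with \eqref{eq:psi} and \eqref{eq:theta}, this shows that $H_m\in\cU$ and
\begin{equation}\label{eq:Hm}
\sup_{z\in\C}(1+|z|)^{d+1}e^{|z-m|}|H_m(z)|/\Omega(z)\le C(1+|m|)^{d+1}e^{a\sigma(m)},\qquad m\in\Z .
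\end{equation}
For $k\in\N$, expand $m^k=(z+(m-z))^k$ to obtain
\[
m^kH_m(z)=\sum_{j=0}^k\binom kjz^{2\lfloor j/2\rfloor}H_{m,k,j}(z),
\]
where $H_{m,k,j}(z)=z^{j-2\lfloor j/2\rfloor}(m-z)^{k-j}H_m(z)$. Since $|m-z|^{k-j}\le(k-j)!\,e^{|z-m|}$, the bound \eqref{eq:Hm} yields
\begin{equation}\label{eq:Hmkj}
[H_{m,k,j}]_0\le C(k-j)!\,(1+|m|)^{d+1}e^{a\sigma(m)},
\end{equation}
with $C$ independent of $m,k,j$.

\emph{Step 2: convergence.} By Lemma \ref{lem:calculus}$(i)$,
\[
m^k\,\Pi(\kappa_{H_m})v=\sum_{j=0}^k\binom kj\Pi(\kappa_{H_{m,k,j}})\Delta^{\lfloor j/2\rfloor}v .
\]
The vector $\Delta^{\lfloor j/2\rfloor}v$ is a sum of at most $n^j$ vectors $\pm X^Iv$ with $|I|\le j$. Fix $p\in\csn(E)$, and apply Lemma \ref{lem:action}$(i)$ to the $\pi$-bounded set $\{X^Iv/W_h(|I|):v\in B,\ I\text{ a word}\}$. By Lemma \ref{lem:decay} and \eqref{eq:Hmkj}, there are $C,N$ such that, for all $v\in B$, $x\in G$, $m\in\Z$, and $k\in\N$,
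\[
|m|^kp(\pi(x)\Pi(\kappa_{H_m})v)\le C\omega_{A,N}(x)(1+|m|)^{d+1}e^{a\sigma(m)}\sum_{j=0}^k\binom kjn^j(k-j)!\,W_h(j).
\]
By Lemma \ref{lem:weights}$(i)$ and $(ii)$, the last sum is at most $(n+1)^kW_h(k)\le CW_{h_1}(k)$. For $m\ne0$ we optimize over $k$ with Lemma \ref{lem:weights}$(iv)$, which gains the factor $|m|e^{-2a\sigma(m)}$. For $m=0$ we take $k=0$. Using $(\gamma)$, we arrive at
\begin{equation}\label{eq:summable}
p(\pi(x)\Pi(\kappa_{H_m})v)\le C\omega_{A,N}(x)(1+|m|)^{d+2}e^{-a\sigma(m)}\le\frac{C'\omega_{A,N}(x)}{(1+|m|)^2}.
\end{equation}
So the series defining $Tv$ converges, and the corresponding series of orbits converges locally uniformly. Hence $\gamma_{Tv}$ is continuous and $T(B)$ is $\pi$-bounded.

\emph{Step 3: the identity.} Let $\Theta$ be the Fourier transform of an even test function. The bound \eqref{eq:summable} allows us to integrate term by term. By Lemmas \ref{lem:action}$(ii)$ and \ref{lem:decay},
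\[
\Pi(\kappa_\Theta)\Pi(f_a)Tv=\sum_{m\in\Z}\Pi(\kappa_{\Theta e^{-a\psi}H_m})v=\sum_{m\in\Z}\Pi(\kappa_{\Theta\,\theta(\cdot-m)})v .
\]
From $1+|m|\le(1+|z|)(1+|z-m|)$ and \eqref{eq:theta}, we get $[\Theta\,\theta(\cdot-m)]_0\le C(1+|m|)^{-2}$. Thus $\sum_m\Theta\,\theta(\cdot-m)$ converges to $\Theta$ in the norm $[\,\cdot\,]_0$, and the last series above sums to $\Pi(\kappa_\Theta)v$. The vector $\Pi(f_a)Tv-v$ is smooth by Lemma \ref{lem:action}$(iii)$, so it vanishes by Lemma \ref{lem:calculus}$(ii)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:reduction}, we may assume that $\star=\{\sigma\}$. Let $B$ be bounded in $E^{\{\sigma\}}$, take $a$ and $T$ from Proposition \ref{prop:division}, and put $B'=\Pi(f_{a/2})T(B)$. By Lemmas \ref{lem:factor} and \ref{lem:action}$(iii)$, we have $f_{a/2}\in\cK_A^{\{\sigma\}}(G)$ and $B'$ is bounded in $E^{\{\sigma\}}$. Finally, $\Pi(f_{a/2})B'=\Pi(f_a)T(B)=B$.
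\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:algebra}]
Again we may assume that $\star=\{\sigma\}$. Take $\pi=L$ on $E=\cR_A(G)$, so that $\Pi(f)u=f*u$. Let $B$ be bounded in $\cK_A^{\{\sigma\}}(G)$. By Lemma \ref{lem:weights}$(ii)$, for large $h$ the set
\[
B_1=\{R^Ju/W_h(|J|):u\in B,\ J\text{ a word}\}
\]
is bounded in $E^{\{\sigma\}}$. Apply Proposition \ref{prop:division} to $B_1$. Each term of the series defining $T$ commutes with $R^J$, so $R^JTu=TR^Ju$ for $u\in B$. Hence
\[
L^IR^J(f_{a/2}*Tu)=L^If_{a/2}*TR^Ju .
\]
Since $T(B_1)$ is bounded in $\cR_A(G)$, the set $B'=f_{a/2}*T(B)$ is bounded in $\cK_A^{\{\sigma\}}(G)$, and $B=f_{a/2}*B'$.
\end{proof}

\section{Compactly supported factors}\label{sec:support}

We say that $\pi$ is of \emph{uniform exponential type} if for each $\pi$-bounded set $B$ there is $N\ge0$ such that $\{e^{-N|x|}\pi(x)v:x\in G,\ v\in B\}$ is bounded. This holds for all representations of compact groups. It also holds for continuous Banach representations, because $\|\pi(x)\|$ is submultiplicative and locally bounded. The next result therefore contains both Theorem \ref{thm:banach} and \cite[Theorem 7.1]{DHV}.

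\begin{theorem}\label{thm:support}
Let $\pi$ be of uniform exponential type, and let $V$ be a neighborhood of $e$. Suppose that $\star=\infty$ or that $\sigma$ is non-quasianalytic. For each bounded set $B\subseteq E^\star$ there are $f\in\cD^\star(G)$ with $\supp f\subseteq V$ and a bounded set $B'\subseteq E^\star$ such that $B=\Pi(f)B'$.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:reduction}, we may assume that $\star=\{\sigma\}$ with $\sigma$ non-quasianalytic. Proposition \ref{prop:division}, with $A=0$, gives $B=\Pi(f_a)T(B)$. Choose $N$ such that $\{e^{-N|x|}\pi(x)w:x\in G,\ w\in T(B)\}$ is bounded, and put $b=N+2c_0+1$. We shall split off from $e^{-a\psi}$ a Paley--Wiener function with no zeros in $S_{b+1}$.

Let $r>0$ be such that $\{|x|\le r\}\subseteq V$. By \cite[Sections 2 and 3]{BMT}, there is a nonzero test function $\phi$ supported in $[-r/2,r/2]$ with $\widehat\phi(s)=O(e^{-\sigma(s)})$. The function $\vartheta(s)=|\widehat\phi(s)|^2+|\widehat\phi(-s)|^2$ is even, nonnegative, real analytic, nonzero, and $O(e^{-2\sigma(s)})$. Its inverse Fourier transform is supported in $[-r,r]$.

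By \eqref{eq:psi}, the function $\psi(z)-\sigma(\re z)$ is bounded on $S_{b+1}$. So we can choose $0<a'\le\min\{1,a/2\}$ with $a'|\im\psi|\le1$ on $S_{b+1}$. Define the even entire function
\[
P(z)=\int_\R e^{-a'\psi(z-s)}\vartheta(s)\,ds .
\]
Its inverse Fourier transform is a test function supported in $[-r,r]$, so $\supp\kappa_P\subseteq V$ by \eqref{eq:support}.

For $z\in S_{b+1}$, the integrand has argument in $[-1,1]$ wherever it is nonzero. Keeping only the range $|s|\le1$, we get
\[
\re P(z)\ge C^{-1}e^{-a'\sigma(\re z)} .
\]
By $(\alpha)$, there is $K\ge1$ with $\sigma(\xi)\le K(\sigma(\xi-s)+\sigma(s)+1)$ for all $\xi,s\in\R$. This gives
\[
|P(z)|\le Ce^{-a'\sigma(\re z)/K},\qquad z\in S_{b+1}.
\]
Consequently, $Q=e^{-a\psi}/P$ is even and holomorphic near $S_b$, with $|Q(z)|\le Ce^{-a\sigma(\re z)/2}$ on $S_b$. Proposition \ref{prop:kernel} and Lemma \ref{lem:weights} provide $h$ such that
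\[
|L^I\kappa_P(x)|+|L^I\kappa_Q(x)|\le CW_h(|I|)e^{-(N+c_0+1)|x|}
\]
for all $I$ and $x$. In particular, $f=\kappa_P\in\cD^{\{\sigma\}}(G)$, and $f*\kappa_Q=f_a$ by \eqref{eq:rules}.

For $w\in T(B)$, the integral $\Pi(\kappa_Q)w$ converges absolutely. The proof of Lemma \ref{lem:action} applies with the single norm $\|\cdot\|_{0,N+c_0}$. It shows that $\Pi(\kappa_Q)w$ is smooth, that $\Pi(f)\Pi(\kappa_Q)w=\Pi(f_a)w$, and that
\[
p(\pi(x)X^I\Pi(\kappa_Q)w)\le C_pe^{N|x|}W_h(|I|),\qquad p\in\csn(E),
\]
uniformly in $w\in T(B)$. Thus $B'=\Pi(\kappa_Q)T(B)$ has the required properties.
\end{proof}

\section{Optimality}\label{sec:sharp}

Suppose that there is a nontrivial continuous homomorphism $\eta\colon G\to\R$. Examples are $\R^n$, all simply connected solvable groups, and $GL_n^+(\R)$. Let $G$ act on pairs of functions on $\R$ by
\[
(\pi(x)w)(s)=w(s-\eta(x)).
\]
We consider this action on the two Fr\'echet spaces
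\[
E_0=\cR_0(\R)^2\qquad\text{and}\qquad E_1=\Big(\bigcap_{A\ge0}\cR_A(\R)\Big)^2,
\]
the second with the norms $p_j(w)=\max_{i=1,2}\sup_se^{j\ell(|s|)}|w_i(s)|$, $j\in\N$. Both representations are continuous, and the first is an $F$-representation. Since $|\eta(x)|\le C|x|$, the second satisfies
\begin{equation}\label{eq:example}
p_j(\pi(x)w)\le C_je^{A_j\ell(|x|)}p_{j+1}(w)
\end{equation}
for suitable $A_j$ and $C_j$. Put
\[
v=(v_1,v_2),\qquad v_1(s)=e^{-s^2},\qquad v_2(s)=\frac{e^{-s^2}}{1+s^2}.
\]
Cauchy's inequalities on discs of radius $1/2$ show that $v$ is an analytic vector of both representations. Hence $v\in E_0^\star\cap E_1^\star$ for every class $\star$.

\begin{theorem}\label{thm:sharp}
With this notation, the following hold.
\begin{enumerate}
\item There are no $f\in L^1_{\mathrm{loc}}(G)$ and $w\in E_1$ such that $v=\int_Gf(x)\pi(x)w\,dx$, with the integral absolutely convergent in $E_1$.
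\item There are no $f\in\bigcap_{A\ge0}\cR_A(G)$ and $w\in E_0$ such that $v=\Pi(f)w$.
\end{enumerate}
\end{theorem}

By $(i)$ and \eqref{eq:example}, the constant $A$ in \eqref{eq:factorial} may not depend on $p$. In particular, $\ell$ cannot be replaced there by any function $\lambda$ with $\lambda(r)/(r\log r)\to\infty$. By $(ii)$, the decay of the factor in Theorem \ref{thm:main} is optimal even for $F$-representations, and Theorem \ref{thm:support} does not extend to them. Some hypothesis on $G$ is needed for such examples, in view of the toroidal case treated in \cite{DM}. The rate $r\log r$ is known as a threshold in a related problem, namely Ostrovskii's extension of the Titchmarsh convolution theorem \cite{Ostrovskii}.

\begin{proof}
Suppose that $f$ and $w$ exist in either case. Then
\begin{equation}\label{eq:moments}
\int_G|f(x)|e^{j\ell(|\eta(x)|)}dx<\infty,\qquad j\in\N .
\end{equation}
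This is clear in $(ii)$. In $(i)$, pick $i$ and $s_0$ with $w_i(s_0)\neq0$. Then \eqref{eq:moments} follows from absolute convergence, because
\[
p_{j+1}(\pi(x)w)\ge|w_i(s_0)|e^{(j+1)\ell(|s_0+\eta(x)|)}\ge C_j^{-1}e^{j\ell(|\eta(x)|)} .
\]

The function $F(z)=\int_Gf(x)e^{-iz\eta(x)}dx$ is entire, and $\widehat v_i=F\widehat w_i$ on $\C$ for $i=1,2$. As $\widehat v_1$ is a Gaussian, $F$ has no zeros, so $F=e^g$ with $g$ entire. For $r,y\ge0$ and $j\ge1$, the quantity $ry-j\ell(r)$ can be positive only if $r<e^{y/j}$. Hence \eqref{eq:moments} gives
\[
\re g(z)\le C_j+|\im z|\,e^{|\im z|/j},\qquad j\ge1 .
\]
By the Borel--Carath\'eodory inequality, $g$ is of exponential type zero.

On the real line, $\widehat v_2$ is a positive multiple of the convolution of $e^{-\xi^2/4}$ and $e^{-|\xi|}$, so $\widehat v_2(\xi)\ge C^{-1}e^{-|\xi|}$. Since $\widehat w_2$ is bounded on $\R$, it follows that $\re g(\xi)\ge-|\xi|-C$. The Borel--Carath\'eodory inequality on the unit disc centered at $\xi\in\R$ now yields
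\[
|g'(\xi)|\le2\Big(\sup_{S_1}\re g-\re g(\xi)\Big)\le C(1+|\xi|).
\]
So $(g'(z)-g'(0))/z$ is an entire function of exponential type zero that is bounded on $\R$. By the Phragm\'en--Lindel\"of principle, it is constant.

Therefore the restriction of $\re g$ to $\R$ is a polynomial. It is bounded above, and it is bounded below by $-|\xi|-C$, so it is constant. Thus $|F|$ is a positive constant on $\R$. But $\eta$ is a submersion, so $F$ is the Fourier transform of an absolutely continuous finite measure. This contradicts the Riemann--Lebesgue lemma.
\end{proof}

\begin{remark}
On $\R^n$, factorization is also known for classes smaller than the analytic one \cite{DPV}. For general groups our range of classes cannot be extended in that direction, because of a lack of entire vectors of the kind observed in \cite{Goodman}.

Let $G$ be the connected $ax+b$ group, with $[H,X]=X$. Suppose that $f\in\cR_0(G)$ is smooth and satisfies $|L^IR^Jf|\le C_hh^{|I|+|J|}(|I|+|J|)!$ for every $h>0$, as in the excluded Beurling class $(\sigma_1)$. Then $u(t)=f(\exp tX)$ extends to an entire function. For real $t$, the functions
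\[
s\mapsto f(\exp(-sH)\exp(tX)\exp(sH))=u(te^{-s})
\]
extend to entire functions that are bounded on $|s|\le4$ uniformly in $t$. Taking $s$ imaginary shows that $u$ is bounded on $\C$, hence constant, hence zero by the decay of $f$. So $f(e)=0$, and applying this to the translates of $f$ gives $f=0$. The corresponding algebra is thus $\{0\}$, and factorization fails even for the trivial representation.
\end{remark}

\end{document}
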